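# The characters of branch groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dudko and Grigorchuk constructed infinitely many, and later continuum many, indecomposable characters of branch groups. We find all of them for a class of branch groups that includes the Grigorchuk, Gupta–Sidki and Hanoi Towers groups and all finite-state regular branch groups. For every countable branch group we map the indecomposable characters onto an explicit inverse limit of finite-dimensional data, and we determine exactly when this map is a bijection. It follows that the Grigorchuk, Gupta–Sidki and three-peg Hanoi Towers groups are Hilbert–Schmidt stable. The same method shows that the Basilica group is Hilbert–Schmidt stable and permutation stable, and that the traces of the first Grigorchuk group form a Bauer simplex.

## 1. Introduction

All abstract groups are countable. A *trace* on $G$ is a positive definite class function $\tau$ with $\tau(1)=1$. The traces form a simplex $\mathrm{Tr}(G)$. Its extreme points are the *characters* (the "indecomposable characters" of [DG1]), and they form the set $\mathrm{Ch}(G)$. Characters correspond to quasi-equivalence classes of finite factor representations. IRS means invariant random subgroup. The Hanoi Towers group is always the group on three pegs.

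### Previous results

- Dudko and Grigorchuk [DG1] proved that every branch group has infinitely many characters, ergodic totally non-free actions and continuous ergodic IRSs.
- Bencs and Tóth [BT] obtained continuum many continuous ergodic IRSs in every weakly branch group, using random translates of closed subsets of the boundary.
- From that construction, Dudko and Grigorchuk [DG2] obtained continuum many characters of weakly branch groups on regular trees. These are measures of fixed-point sets of actions.
- Zheng [Z] proved that IRSs of weakly branch groups contain derived subgroups of rigid stabilizers. She deduced permutation stability for a class of just-infinite branch groups that includes the first Grigorchuk group.

To our knowledge, the characters had not been classified for any finitely generated branch group, and Hilbert–Schmidt stability of the Grigorchuk and Basilica groups was not known.

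### Notation

Let $T$ be a locally finite spherically homogeneous rooted tree, with levels $V_n$, boundary $X$ and uniform measure $\mu$ on $X$. Write $V_m(v)$ for the vertices of $V_m$ below $v$, and $X_v$ for the cylinder of $v$. For $S\subset V_n$ put $X_S=\bigcup_{v\in S}X_v$. The level is part of the datum $S$, even if $S=\varnothing$. Write $S'\to S$ if $S\subset V_n$ is the set of parents of $S'\subset V_{n+1}$.

For a closed set $C\subset X$ put $C_n=\{v\in V_n:X_v\cap C\ne\varnothing\}$. The map $C\mapsto(C_n)$ identifies the space $\mathcal F$ of closed subsets of $X$ with the compact space of sequences $(S_n)$ such that $S_{n+1}\to S_n$.

Let $G\le\operatorname{Aut}T$ be level-transitive, and let $R_v$ be the subgroup of elements supported in $X_v$. With a prime denoting the derived subgroup, put
$$R(n)=\prod_{v\in V_n}R_v,\qquad D_m(v)=\prod_{u\in V_m(v)}R_u',\qquad D_m=R(m)',$$
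$$L_S=\{g\in G: g\text{ fixes }X_S\text{ pointwise}\}.$$
The group $G$ is *weakly branch* if every $R_v$ is nontrivial, and *branch* if every $R(n)$ has finite index.

Let $K$ be the closure of $G$ in $\operatorname{Aut}T$. For $C\in\mathcal F$, let $\nu_C$ be the law of $kC$ for Haar-random $k\in K$.

**Definition.** $G$ is *tame* if for all $g\in G$ and $C\in\mathcal F$ the set
$$\mathcal B_g=\{B\in\mathcal F: B\subset\operatorname{Fix}g,\ B\not\subset\operatorname{int}\operatorname{Fix}g\}$$
is $\nu_C$-null.

In Section 7 we show that the following groups are tame:

- finite-state regular branch groups;
- level-transitive groups generated by automata of bounded or polynomial activity;
- the Grigorchuk groups $G_\omega$.

### New results

Let $G$ be branch. Let $\Omega_n$ be the set of pairs $(S,\rho)$, where $S\subset V_n$ and $\rho$ is an equivalence class of finite-dimensional irreducible unitary representations of $L_S$. The group $G$ acts on $\Omega_n$ by conjugation. For $v\in V_n$, the group $R_v$ centralizes $L_S$ if $v\in S$ and lies in $L_S$ otherwise. So $R(n)$ acts trivially on $\Omega_n$, and all orbits are finite.

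If $S'\to S$, then $L_S$ is normal in $L_{S'}$. For $(S',\rho')\in\Omega_{n+1}$, Clifford's theorem says that the irreducible constituents $\rho$ of $\rho'|_{L_S}$ are conjugate under $L_{S'}$. Hence $(S',\rho')\mapsto(S,\rho)$ defines a map $\Omega_{n+1}/G\to\Omega_n/G$. Put
$$\Lambda(G)=\varprojlim\ \Omega_n/G .$$
A point of $\Lambda(G)$ is thus represented by a closed set $C$ and irreducible representations $\rho_n$ of $L_{C_n}$, each contained in the restriction of the next. Two such data give the same point if and only if they are conjugate at each level.

For an orbit $O\subset\Omega_n$ define a trace on $G$ by
$$\theta_O(g)=\frac1{|O|}\sum_{(S,\rho)\in O,\ g\in L_S}\operatorname{tr}\rho(g),$$
where $\operatorname{tr}$ is the normalized matrix trace.

**Theorem A (classification).** For every branch group $G$ there is a canonical surjection $\mathrm{Ch}(G)\to\Lambda(G)$. It is a bijection if and only if $G$ is tame. In that case the character with parameter $\lambda=(O_n)$ is
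$$\chi_\lambda(g)=\lim_{n\to\infty}\theta_{O_n}(g).$$
Its factor is finite-dimensional if $C=\varnothing$, and of type II$_1$ otherwise.

The proof rests on a structure theorem for all weakly branch groups. Consider families $(\psi_S)$ of positive definite functions on $G$, possibly zero, indexed by all subsets of all levels. Call such a family *admissible* if for every $S$:

- **(A1)** $\psi_S=\sum_{S'\to S}\psi_{S'}$;
- **(A2)** $\psi_S(g)=0$ unless $g$ fixes every vertex of $S$;
- **(A3)** $\sup\{|\psi_S(g)-\psi_S(1)|:g\in L_S\cap D_m\}\to0$ as $m\to\infty$.

Its *sum* $\sum_{S\subset V_n}\psi_S$ does not depend on $n$.

**Theorem B (structure).** Let $G$ be weakly branch.

1. Every trace $\tau$ is the sum of exactly one admissible family $(\tau_S)$.
2. The formula $\nu_\tau\{B:B_n=S\}=\tau_S(1)$ defines a $K$-invariant probability measure on $\mathcal F$, and $|\tau(g)|\le\nu_\tau\{B:B\subset\operatorname{Fix}g\}$.
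3. For every closed set $C$, the function $\chi_C(g)=\nu_C\{B:B\subset\operatorname{Fix}g\}$ is a character, and it determines the $K$-orbit of $C$.

The functions $\chi_C$ are among those studied in [DG2].

A group is *Hilbert–Schmidt stable* if every asymptotic homomorphism to unitary groups $U(d_j)$ is pointwise asymptotic to a sequence of homomorphisms, in the normalized Hilbert–Schmidt norm. *Permutation stability* is the analogue for symmetric groups with the normalized Hamming metric.

**Theorem C (approximation and stability).** Let $G$ be tame and weakly branch.

1. Every trace of $G$ is a limit of traces pulled back from the proper quotients $G/D_m$. The same holds for IRSs.
2. Suppose that $G$ is branch, or that $G$ is finitely generated with all proper quotients virtually nilpotent. Then every trace is a pointwise limit of normalized traces of finite-dimensional unitary representations. If $G$ is also amenable, it is Hilbert–Schmidt stable. If it is amenable and finitely generated, it is permutation stable as well.

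**Corollary.** The following groups are Hilbert–Schmidt stable and permutation stable:

- every branch group generated by finitely many bounded automata, including the first Grigorchuk group, the Gupta–Sidki groups and the Hanoi Towers group;
- every $G_\omega$ for which all three symbols occur infinitely often in $\omega$;
- the Basilica group.

Permutation stability for the just-infinite groups in the first item, and for an uncountable family of the $G_\omega$, is due to Zheng [Z].

**Theorem D (just-infinite groups).** Let $G$ be a tame just-infinite branch group.

1. $\mathrm{Ch}(G)$ is exactly the pointwise closure of the set of normalized irreducible characters of finite quotients of $G$. In particular it is compact, so $\mathrm{Tr}(G)$ is a Bauer simplex.
2. Let $\Xi_n$ be the set of pairs $(S,A)$ with $S\subset V_n$ and $A\le L_S$ of finite index. Map $(S',A')$ to $(S,A'\cap L_S)$ when $S'\to S$. The ergodic IRSs of $G$ are in bijection with $\varprojlim\Xi_n/G$. Every ergodic IRS, and every ergodic totally non-free action, is isomorphic to an inverse limit of finite transitive actions.

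For non-tame groups we do not describe the fibres in Theorem A. Such groups behave differently: Section 7 gives an amenable branch group that is not Hilbert–Schmidt stable.

## 2. A vanishing estimate

In Sections 2 and 3, $G$ is weakly branch. We have $D_{m+1}(v)\le D_m(v)$, and for $S\subset V_n$ and $m\ge n$,
$$L_S\cap D_m=\prod_{v\in V_n\setminus S}D_m(v).$$

**Lemma 1.** Fix a vertex $v$.

(a) For each $l\ge|v|$, all orbits of $D_l(v)$ on $V_m(v)$ have the same size $s_m$, and $s_m\to\infty$.

(b) For each $d$ there is $m$ such that every representation of $R_v$ of dimension at most $d$ is trivial on $D_m(v)$.

*Proof.* First, $R_u'\ne1$ for every $u$. Indeed, take $g\in R_u$ moving a vertex $w$, and $1\ne h\in R_w$. Then $ghg^{-1}\in R_{gw}$ differs from $h$.

(a) The stabilizer of $v$ normalizes $H=D_l(v)$ and is transitive on $V_m(v)$. So the $H$-orbits have a common size $s_m$, which is nondecreasing in $m$. Suppose it is constant from some level $m\ge l$ on, and let $u\in V_m(v)$. Comparing indices shows that the stabilizer of $u$ in $H$ fixes every vertex below $u$. This is impossible, because it contains $R_u'$.

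(b) By (a), choose $m$ so that all $R_v$-orbits on $V_m(v)$ have more than $d^2$ points. Given $\rho$ of dimension at most $d$, let $U$ be the set of $u\in V_m(v)$ for which $\rho(R_u)$ is nonabelian. This set is $R_v$-invariant.

For $u\in U$ choose noncommuting $x_u,y_u\in\rho(R_u)$. If $\sum c_ux_u=0$, taking the additive commutator with $y_w$ gives $c_w=0$. So the $x_u$ are linearly independent and $|U|\le d^2$. Hence $U=\varnothing$. ∎

The linear independence argument is the one behind Abért's proof that weakly branch groups are not linear [A].

**Lemma 2.** Let $Q$ be a von Neumann algebra with a faithful normal finite trace $\tau$. Let $N\subset Q$ be a unital von Neumann subalgebra with no summand of type I$_d$ for $d<k$. If $u\in Q$ is unitary and $uNu^*$ commutes with $N$, then $|\tau(u)|\le\tau(1)/k$.

*Proof.* Write $1=\sum_ip_i$, where each $p_i$ belongs to a family of $k$ orthogonal equivalent projections of $N$. To do so, use diagonal matrix units in each type I$_d$ summand, and divide the unit of the type II summand into $k$ equivalent parts.

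Put $q_i=up_iu^*$. Since $q_i$ commutes with $N$, the functional $x\mapsto\tau(xq_i)$ is a positive trace on $N$. Thus $\tau(p_iq_i)\le\tau(q_i)/k$. As $p_iq_i$ is a projection,
$$|\tau(u)|=\Big|\sum_i\tau(p_iup_i)\Big|=\Big|\sum_i\tau(p_iq_iu)\Big|\le\sum_i\tau(p_iq_i)\le\frac{\tau(1)}k.\qquad∎$$

Let $W=C^*(G)^{**}$ be the von Neumann algebra of the universal representation of $G$. Positive definite functions extend to normal positive functionals on $W$, and traces extend to normal tracial states.

For $H\le G$, let $P(H)$ be the projection onto the $H$-fixed vectors. Such projections are also used in [DG1]. Let $p$ be a symmetric probability measure on $H$ with full support and $p(1)\ge\frac12$. The spectral theorem gives
$$P(H)=\lim_{j\to\infty}\sum_{h\in H}p^{*j}(h)\,h\quad\text{strongly}.\tag{1}$$
So $P(H)$ lies in the von Neumann algebra generated by $H$. It commutes with the normalizer of $H$.

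Put $z_v^m=P(D_m(v))$. These projections increase with $m$, and we write $z_v=z_v^\infty$ for their limit. Projections attached to vertices of one level commute. For $|v|<m\le\infty$, the projection $z_v^m$ is the product of the $z_w^m$ over the children $w$ of $v$.

For $S\subset V_n$ and $n\le m\le\infty$ define
$$e_S^m=\prod_{v\in S}(1-z_v^m)\prod_{v\in V_n\setminus S}z_v^m,\qquad e_S=e_S^\infty .$$
For fixed $n$ and $m$ these projections are orthogonal and have sum $1$. Moreover,
$$ge_S^mg^{-1}=e_{gS}^m,\qquad e_S=\sum_{S'\to S}e_{S'},\qquad e_S^m\to e_S\ \text{ strongly}.\tag{2}$$
In particular, $e_S^m$ commutes with $L_S$ and $R(n)$.

Finally, put $P_S^m=P(L_S\cap D_m)=\prod_{v\in V_n\setminus S}z_v^m$. These projections commute with $e_S$ and $L_S$, and
$$e_SP_S^m\nearrow e_S\qquad(m\to\infty).\tag{3}$$

**Lemma 3.** For all $n,k$ there is a finite $m_0\ge n$ with the following property. If $m_0\le m\le\infty$ and $g\in G$ moves some vertex of $S\subset V_n$, then
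$$|\tau(e_S^mg)|\le\tau(e_S^m)/k\qquad\text{for every }\tau\in\mathrm{Tr}(G).$$
In particular, $\tau(e_Sg)=0$.

*Proof.* By Lemma 1(b), choose $m_0$ so that for each $v\in V_n$, every representation of $R_v$ of dimension less than $k$ is trivial on $D_{m_0}(v)$.

If $gS\ne S$, then $\tau(e_S^mg)=\tau(e_S^mge_S^m)=\tau(e_S^me_{gS}^mg)=0$.

Suppose that $gS=S$, and take $v\in S$ with $gv\ne v$. Let $\pi:W\to M$ be the GNS representation of $\tau$, and put $e=\pi(e_S^m)$. We may assume $e\neq 0$. Let $N=e\,\pi(R_v)''$, a von Neumann algebra with unit $e$.

Suppose $cN\cong M_d(C(Y))$ is a summand of $N$ with $d<k$. Evaluation at each point of $Y$ gives a $d$-dimensional representation of $R_v$. Hence $\pi(h)c=c$ for $h\in D_{m_0}(v)$, and so $c\le\pi(z_v^m)$. Also $c\le e\le1-\pi(z_v^m)$, so $c=0$.

The unitary $e\pi(g)\in eMe$ conjugates $N$ onto $e\,\pi(R_{gv})''$, which commutes with $N$. Lemma 2 gives the estimate. For $m=\infty$, let $k\to\infty$. ∎

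## 3. Proof of Theorem B

**Existence.** Put $\tau_S(g)=\tau(e_Sg)=\tau(e_Sge_S)$. This function is positive definite. Property (A1) follows from (2), and (A2) follows from Lemma 3.

For $g\in L_S\cap D_m$ we have $1-g=(1-P_S^m)(1-g)(1-P_S^m)$. Therefore
$$|\tau_S(1)-\tau_S(g)|\le2\,\tau\big(e_S(1-P_S^m)\big),$$
and (3) gives (A3).

The map $\tau\mapsto\tau_S$ is affine, and
$$\tau_{hS}(hgh^{-1})=\tau_S(g).\tag{4}$$

**Uniqueness.** Let $(\psi_S)$ be admissible with sum $\tau$, and fix $S\subset V_n$. For $v\in V_n\setminus S$, properties (A3) and (1) give $\psi_S(1-z_v)=0$.

Now let $v\in S$ and $H=D_l(v)$, and take $p$ as in (1). Fix $m\ge n$. Each $U\subset V_m$ that projects onto $S$ contains a vertex $u_U$ below $v$. By (A1) and (A2),
$$\Big|\sum_hp^{*j}(h)\psi_S(h)\Big|\le\sum_U\psi_U(1)\;p^{*j}\{h:hu_U=u_U\}.$$
By (1), applied to $\ell^2(Hu_U)$, the last probability tends to $1/s_m$ as $j\to\infty$. Hence $\psi_S(z_v^l)\le\psi_S(1)/s_m$. Letting $m\to\infty$ and then $l\to\infty$ gives $\psi_S(z_v)=0$.

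It follows that $\psi_S(1-e_S)=0$ for every $S$. The $e_S$ of one level are orthogonal, so the Cauchy–Schwarz inequality gives
$$\tau(e_Sg)=\sum_{U\subset V_n}\psi_U(e_Sg)=\psi_S(g).$$

**Part 2.** By (A1), $\nu_\tau$ is a well-defined probability measure. By (4) it is $G$-invariant. It is $K$-invariant because $G$ and $K$ induce the same permutations of each level. By (A2),
$$|\tau(g)|\le\nu_\tau\{B:g\text{ fixes every vertex of }B_n\}.$$
These sets decrease to $\{B:B\subset\operatorname{Fix}g\}$.

**Part 3.** The functions $g\mapsto\nu_C\{B:B_n=S,\ B\subset\operatorname{Fix}g\}$ are integrals of indicator functions of subgroups, so they are positive definite. The function indexed by $S$ is constant on $L_S$. They form an admissible family whose sum is the trace $\chi_C$. By uniqueness, $\nu_{\chi_C}=\nu_C$. The support of this measure is the $K$-orbit of $C$.

Suppose $\chi_C=\frac12(\tau'+\tau'')$. Then $\nu_{\tau'}$ and $\nu_{\tau''}$ are invariant and bounded by $2\nu_C$. Under each of them, $B_n$ is therefore uniform on the orbit of $C_n$, so both equal $\nu_C$. Part 2 gives $|\tau'|,|\tau''|\le\chi_C$ pointwise. Hence $\tau'=\tau''=\chi_C$. ∎

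Tameness enters through the next lemma. Put $\tau^{(n)}=\sum_{S\subset V_n}1_{L_S}\tau_S$.

**Lemma 4.** If $G$ is tame, then $\nu(\mathcal B_g)=0$ for every $G$-invariant probability measure $\nu$ on $\mathcal F$. Moreover, $\tau^{(n)}\to\tau$ pointwise for every trace $\tau$.

*Proof.* The measure $\nu$ is $K$-invariant, so Fubini's theorem gives $\nu(\mathcal B_g)=\int\nu_C(\mathcal B_g)\,d\nu(C)=0$.

By (A2),
$$|\tau(g)-\tau^{(n)}(g)|\le\nu_\tau\{B:g\text{ fixes every vertex of }B_n,\ g\notin L_{B_n}\}.$$
By compactness, $B\subset\operatorname{int}\operatorname{Fix}g$ if and only if $g\in L_{B_n}$ for all large $n$. So the sets on the right decrease to $\mathcal B_g$. ∎

## 4. Proof of Theorem A

Let $G$ be branch. We use the following elementary fact.

$(*)$ *Let a finite group $F$ act on an abelian von Neumann algebra, preserving a faithful state $\tau$ and fixing only scalars. Then the algebra is finite-dimensional, and $F$ is transitive on its minimal projections.*

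Indeed, for a nonzero projection $p$, the sum $\sum_{f\in F}f(p)$ is a scalar that is at least $1$. So $\tau(p)\ge1/|F|$, and the algebra is finite-dimensional. The sum of an orbit of minimal projections is fixed, so it equals $1$.

In particular, a finite factor generated by a representation of a virtually abelian group is finite-dimensional. To see this, apply $(*)$ to the algebra generated by an abelian normal subgroup of finite index.

For an orbit $O\subset\Omega_n$ and $S\subset V_n$, put
$$\varphi_S^O=\frac1{|O|}\sum_{\rho:\,(S,\rho)\in O}\operatorname{tr}\rho\quad\text{on }L_S,$$
and extend it by zero to $G$. Then $\varphi_S^O$ is positive definite and $\theta_O=\sum_S\varphi_S^O$.

Say that a trace $\tau$ has *parameter* $(O_n)$ if
$$\tau_S=\varphi_S^{O_n}\ \text{ on }L_S\qquad\text{for all }n\text{ and all }S\subset V_n.\tag{5}$$
Characters of inequivalent finite-dimensional irreducible representations are linearly independent. So a trace has at most one parameter. For the same reason, restricting (A1) to $L_S$ shows that $O_{n+1}$ maps to $O_n$. Thus every parameter lies in $\Lambda(G)$.

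Let $F_\lambda$ be the set of traces with parameter $\lambda$.

**Step 1: every character has a parameter.** Work in the factor $M$ of a character $\tau$, and omit the GNS representation from the notation. Fix $n$. For $S\subset V_n$, let $N_S$ be the von Neumann algebra generated by $e_SL_S$, with unit $e_S$. Let $Z$ be the direct sum of the centres of the $N_S$.

The group $G$ acts on $Z$ by conjugation, and it fixes only scalars because $M$ is a factor. For $v\in V_n$, the group $R_v$ commutes with $e_S$, and it either centralizes $L_S$ or lies in $L_S$. So $R(n)$ acts trivially on $Z$. By $(*)$, $Z$ has finitely many minimal projections, and $G$ permutes them transitively.

Let $p\le e_S$ be one of them. Then $pN_S$ is a finite factor. The projections $pP_S^m$ are central in it and increase to $p$, so $pP_S^m=p$ for some $m$. Hence $pN_S$ is generated by a representation of $L_S/(L_S\cap D_m)$. This group embeds in $G/R(m)'$, which is virtually abelian. So $pN_S$ is a matrix algebra.

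We obtain an irreducible representation $\rho_p$ of $L_S$ with $\tau(pg)=\tau(p)\operatorname{tr}\rho_p(g)$ for $g\in L_S$. Distinct $p\le e_S$ give inequivalent representations, since $e_SL_S$ generates $\bigoplus_{p\le e_S}pN_S$. Thus $p\mapsto(S,\rho_p)$ is an equivariant bijection onto an orbit $O_n$, and $\tau(p)=1/|O_n|$. This proves (5) and defines the map $\mathrm{Ch}(G)\to\Lambda(G)$.

**Step 2: for $\lambda=(O_n)\in\Lambda(G)$, the limit $\theta_\lambda=\lim\theta_{O_n}$ exists and lies in $F_\lambda$.** Write $\varphi_S=\varphi_S^{O_n}$.

For $(S',\rho')\in O_{n+1}$ and $S'\to S$, the restriction of $\operatorname{tr}\rho'$ to $L_S$ is a convex combination of functions $\operatorname{tr}\rho$ with $(S,\rho)\in O_n$. Averaging the coefficients over $O_{n+1}$ gives a $G$-invariant probability vector on $O_n$, which must be uniform. Therefore
$$\sum_{S'\to S}\varphi_{S'}=\varphi_S\quad\text{on }L_S.\tag{6}$$

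For $S\subset V_n$ and $m\ge n$, let $\psi_S^m$ be the sum of the $\varphi_U$ over all $U\subset V_m$ that project onto $S$. Put
$$a_m(g)=\sum_{U\subset V_m,\ g\in L_U}\varphi_U(1)\le1 .$$
By (6) and $|\varphi_U|\le\varphi_U(1)1_{L_U}$,
$$|\psi_S^{m+1}(g)-\psi_S^m(g)|\le a_{m+1}(g)-a_m(g).$$
So $\psi_S=\lim_m\psi_S^m$ exists.

These functions are positive definite, satisfy (A1) and (A2), and agree with $\varphi_S$ on $L_S$. By Lemma 1(b), each $\rho$ with $(S,\rho)\in O_n$ is trivial on $L_S\cap D_m$ for large $m$. This gives (A3). The sum of the family is the trace $\theta_\lambda$. By uniqueness in Theorem B, $\theta_\lambda\in F_\lambda$.

**Step 3: $F_\lambda$ is a compact face of $\mathrm{Tr}(G)$.** It is convex because $\tau\mapsto\tau_S$ is affine.

Consider the families $(\psi_S)$ of positive definite functions that satisfy (A1) and (A2), agree with $\varphi_S$ on $L_S$, and have conjugation-invariant sum. They form a compact set for pointwise convergence, and they satisfy (A3) automatically. By Theorem B, $F_\lambda$ is the image of this set under the continuous sum map. So $F_\lambda$ is compact.

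Suppose $\frac12(\tau'+\tau'')\in F_\lambda$. By (4), $\tau'_S|_{L_S}$ is a positive tracial functional on $\mathbb C[L_S]$, and it is dominated by $2\varphi_S$. By Cauchy–Schwarz it vanishes on the kernel of $\bigoplus_{\rho:(S,\rho)\in O_n}\rho$. It is therefore a combination $\sum_\rho c(S,\rho)\operatorname{tr}\rho$ over these $\rho$. The coefficients have total sum $1$ over $O_n$, and they are $G$-invariant by (4). So they all equal $1/|O_n|$. Hence $\tau'\in F_\lambda$, and likewise $\tau''\in F_\lambda$.

By the Krein–Milman theorem, $F_\lambda$ is the closed convex hull of the characters it contains. Since it is nonempty, $\mathrm{Ch}(G)\to\Lambda(G)$ is onto.

**Step 4: injectivity.** For $\tau\in F_\lambda$ we have $\tau^{(n)}=\theta_{O_n}$. If $G$ is tame, Lemma 4 gives $F_\lambda=\{\theta_\lambda\}$. So the map is bijective, and the stated formula holds.

If $G$ is not tame, choose $C$ and $g$ with $\nu_C(\mathcal B_g)>0$. Let $O_n$ be the orbit of $(C_n,\text{trivial representation})$, and let $\lambda=(O_n)$. The proof of Theorem B(3) shows that $\chi_C\in F_\lambda$. But
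$$\theta_\lambda(g)=\nu_C\{B:B\subset\operatorname{int}\operatorname{Fix}g\}<\chi_C(g).$$
So $F_\lambda$ has more than one point, and it contains at least two characters.

**Type of the factor.** If $C=\varnothing$, then (5) at level $0$ gives $\chi_\lambda=\operatorname{tr}\rho_0$. If $C\ne\varnothing$, it gives $\chi_\lambda(z_{\rm root})=0$, so the representation is nontrivial on every $D_m$. By Lemma 1(b) the factor is then infinite-dimensional, hence of type II$_1$. ∎

## 5. Proof of Theorem C

We use the following known results.

- **[HS]** An amenable group is Hilbert–Schmidt stable if and only if every trace is a pointwise limit of normalized traces of finite-dimensional unitary representations.
- **[LV]** Finitely generated virtually nilpotent groups are Hilbert–Schmidt stable.
- **[BLT, Theorem 1.3 and Corollary 8.2]** A finitely generated amenable group is permutation stable if and only if every IRS is *co-sofic*, that is, a weak limit of IRSs supported on finite-index subgroups. Virtually polycyclic groups are permutation stable.
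- **[Z, Corollary 1.5]** For an IRS of a weakly branch group, almost every subgroup $H$ has this property: whenever $X_v\cap\operatorname{Fix}H=\varnothing$, the group $H$ contains $D_m(v)$ for some $m$. This is stated there for ergodic IRSs, and the general case follows by ergodic decomposition.

Zheng's result is used only for the statements about IRSs and their consequences. The truncation of subgroups below is in the spirit of her proof of co-soficity.

First observe that
$$g\notin L_S\ \Longrightarrow\ g\notin L_SD_m\ \text{ for all large }m.\tag{7}$$
Indeed, for large $m$ such a $g$ moves a vertex of $V_m$ below $S$, while $L_S$ and $D_m$ fix all these vertices.

**Traces.** Fix a trace $\tau$ and a level $n$. For $m\ge n$ and $S\subset V_n$ define
$$\sigma_S^m(ld)=\tau(e_SP_S^m\,l)\qquad(l\in L_S,\ d\in D_m),$$
and put $\sigma_S^m=0$ outside the subgroup $L_SD_m$. The right side is a positive definite function on $L_S/(L_S\cap D_m)\cong L_SD_m/D_m$. So $\sigma_S^m$ is well defined, positive definite, and factors through $G/D_m$.

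The sum $\sigma^m=\sum_{S\subset V_n}\sigma_S^m$ is conjugation invariant. By (3) and (7), $\sigma^m\to\tau^{(n)}$ pointwise. Hence the traces $\sigma^m/\sigma^m(1)$ converge to $\tau^{(n)}$. By Lemma 4, $\tau^{(n)}\to\tau$.

**IRSs.** For a subgroup $H$ put $S_n(H)=(\operatorname{Fix}H)_n$ and $H_n=H\cap L_{S_n(H)}$. These are Borel equivariant functions of $H$.

Let $H$ be distributed according to an IRS. Lemma 4, applied to the law of $\operatorname{Fix}H$, and Zheng's result show that almost surely
$$H_n\nearrow H,\qquad H_n\supset L_{S_n(H)}\cap D_m\ \text{ for each }n\text{ and all large }m.\tag{8}$$
By (7) and (8), $H_nD_m$ decreases to $H_n$ as $m\to\infty$. So the IRS lies in the closure of the laws of the subgroups $H_nD_m$. These laws are IRSs pulled back from $G/D_m$. This proves part 1.

**Part 2.** If $G$ is branch, then $G/D_m$ is virtually abelian, so its characters are finite-dimensional. By Krein–Milman, its traces are limits of rational convex combinations of such characters. These combinations are normalized traces of finite-dimensional representations. If $G/D_m$ is finitely generated and virtually nilpotent, the same conclusion follows from [LV] and [HS].

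Part 1 transfers this approximation property to $G$. For amenable $G$, [HS] then gives Hilbert–Schmidt stability.

If $G$ is finitely generated, then in both cases $G/D_m$ is virtually polycyclic, so its IRSs are co-sofic. By part 1, all IRSs of $G$ are co-sofic. For amenable $G$, [BLT] gives permutation stability. ∎

*Proof of the Corollary.* All the listed groups are tame by Section 7. Groups generated by bounded automata are amenable [BKN]. The listed $G_\omega$ are branch groups of intermediate growth [G, BGS]. The Basilica group is weakly branch [GZ] and amenable [BV], and all its proper quotients are virtually nilpotent [F, Section 4]. ∎

## 6. Proof of Theorem D

Now each $D_m$ has finite index in $G$, since it is a nontrivial normal subgroup.

**Part 1.** Let $\mathcal A$ be the set of $x\in W$ for which there is a norm-bounded sequence $x_j\in\mathbb C[G]$ with
$$\sup_{\tau\in\mathrm{Tr}(G)}\tau\big((x-x_j)^*(x-x_j)\big)\to0.$$
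This is a $*$-algebra containing $\mathbb C[G]$. For $x\in\mathcal A$, the function $\tau\mapsto\tau(x)$ is continuous on $\mathrm{Tr}(G)$.

*Claim: $z_v^l\in\mathcal A$ for finite $l$.* Put $H=D_l(v)$ and fix $k$. Choose $n\ge l$ so that the $H$-orbits on $V_n(v)$ have at least $k$ points. Let $m=m_0$ be given by Lemma 3 for $n$ and $k$.

Let $F$ be a transversal in $H$ of the finite-index normal subgroup $D_m(v)=H\cap D_m$, and put $b=|F|^{-1}\sum_{t\in F}t$. Then $\|b\|\le1$ and $bz_v^m=z_v^l$. Therefore
$$\tau\big((b-z_v^l)^*(b-z_v^l)\big)=\tau\big((1-z_v^m)b^*b\big)=\sum_{S\subset V_n,\ S\cap V_n(v)\ne\varnothing}\tau(e_S^mb^*b).$$
For each such $S$, fix $u\in S\cap V_n(v)$. The proportion of pairs $(s,t)\in F^2$ with $s^{-1}tu=u$ is $1/|Hu|\le1/k$. For every other pair, Lemma 3 gives $|\tau(e_S^ms^{-1}t)|\le\tau(e_S^m)/k$. So the sum is at most $2/k$ for every $\tau$, which proves the claim.

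Thus $e_S^m$ and $P_S^m$ lie in $\mathcal A$ for finite $m$. For $(S,\rho)\in\Omega_n$, let $p_{S,\rho}\in W$ be the $\rho$-isotypic projection for $L_S$. By Lemma 1(b), $\rho$ factors through a finite group $L_S/(L_S\cap D_l)$. So $p_{S,\rho}\in P_S^l\,\mathbb C[L_S]\subset\mathcal A$.

For an orbit $O\subset\Omega_n$ and $n\le m\le\infty$, put
$$p_O^m=\sum_{(S,\rho)\in O}e_S^m\,p_{S,\rho}.$$
The terms are orthogonal projections permuted by $G$, so $p_O^m$ is a central projection of $W$. Every character takes the value $0$ or $1$ on it.

Let $\tau$ lie in the closure of $\mathrm{Ch}(G)$. By continuity, $\tau(p_O^m)\in\{0,1\}$ for finite $m$. By (2), the same holds for $m=\infty$. Since $\sum_\rho p_{S,\rho}\ge P_S^l$ for every $l$, (3) gives $\sum_Op_O^\infty=1$. So exactly one orbit $O_n\subset\Omega_n$ satisfies $\tau(p_{O_n}^\infty)=1$. For $g\in L_S$ we get
$$\tau_S(g)=\sum_{\rho:\,(S,\rho)\in O_n}\tau(e_Sp_{S,\rho})\operatorname{tr}\rho(g).$$
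By invariance, all the weights equal $1/|O_n|$. Thus $\tau$ has a parameter, and by Steps 3 and 4 of Section 4 it is a character. So $\mathrm{Ch}(G)$ is closed.

By Theorem C(1), $\mathrm{Tr}(G)$ is the closed convex hull of the characters of the finite groups $G/D_m$. By Milman's converse to the Krein–Milman theorem, these characters are dense in $\mathrm{Ch}(G)$.

**Part 2.** Let $(S,A)\in\Xi_n$. Lemma 1(b), applied to $\ell^2(L_S/A)$, shows that $A\supset L_S\cap D_m$ for some $m$. For each $m$, the pairs with this property form a finite invariant set. Hence $\Xi_n$ is countable and has finite orbits.

Given an ergodic IRS, (8) shows that $(S_n(H),H_n)\in\Xi_n$ almost surely. By ergodicity, its law is uniform on a single orbit $O_n$. These orbits form a point of $\varprojlim\Xi_n/G$.

Conversely, let $(O_n)$ be such a point. The space $Y=\varprojlim O_n$ has a unique invariant probability measure, which is therefore ergodic. For $y=(S_n,A_n)_n\in Y$, put $H(y)=\bigcup_nA_n$. Then
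$$\operatorname{Fix}H(y)=\bigcap_nX_{S_n},\qquad H(y)\cap L_{S_n}=A_n .$$
For the first equality, note that if $v\in V_n\setminus S_n$, then $A_n$ contains some $D_m(v)$, which has no fixed point in $X_v$ by Lemma 1(a).

So $y\mapsto H(y)$ is an equivariant Borel injection, and it identifies $Y$ with an ergodic IRS whose orbit sequence is $(O_n)$. Since $H=\bigcup_nH_n$ almost surely, every ergodic IRS arises in this way from its own orbit sequence.

Finally, by Vershik's theorem ([V], proved in detail in [DG1]), the stabilizer map identifies a totally non-free action with its IRS. ∎

## 7. Tame and non-tame groups

For $x\in X$, let $x_n$ be its vertex at level $n$. Call $x$ a *density point* of $E\subset X$ if $\mu(E\cap X_{x_n})/\mu(X_{x_n})\to1$. The *section* $g|_v$ is defined by $g(vw)=g(v)\,g|_v(w)$. An automorphism of a regular tree is *finite-state* if it has finitely many sections.

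**Proposition 5.** A level-transitive group $G$ is tame under either of the following conditions.

(a) $T$ is $d$-regular and all elements of $G$ are finite-state. Moreover, $G$ has a finite-index subgroup $J$ such that, for each $v$, the copy of $J$ acting below $v$ and trivially elsewhere lies in $G$. This includes all finite-state regular branch groups.

(b) For each $g\in G$, the topological boundary $\partial\operatorname{Fix}g$ is countable and contains no density point of $\operatorname{Fix}g$.

*Proof.* Fix $g\in G$ and a closed set $C$.

(a) The closure of $J$ has finitely many orbits on $X$. They are clopen, so they are unions of cylinders of some level $r$. Let $K(n)$ be the pointwise stabilizer of $V_n$ in $K$. Then
$$X_{x_{n+r}}\subset K(n)x\subset X_{x_n}\qquad\text{for all }x,n.$$
Choose $c>0$ such that every nontrivial section of $g$ moves a set of measure at least $c$.

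Let $E=\{k\in K:kC\subset\operatorname{Fix}g\}$. By martingale convergence, for almost every $k\in E$ the relative Haar measure of $E$ in $K(n)k$ tends to $1$.

Suppose $kC\in\mathcal B_g$, and pick $x\in kC\cap\partial\operatorname{Fix}g$. Then $g$ fixes $x_{n+r}$ and has a nontrivial section there. For Haar-random $h\in K(n)$, the point $hx$ is distributed as the normalized restriction of $\mu$ to $K(n)x$. So $hx\notin\operatorname{Fix}g$ with probability at least $cd^{-r}$.

The relative measure of $E$ in $K(n)k$ is therefore at most $1-cd^{-r}$ for every $n$. Hence such $k$ form a null set.

(b) Fix $x\in\partial\operatorname{Fix}g$. For Haar-random $k$, the point $k^{-1}x$ has law $\mu$. By the density theorem, almost surely either $k^{-1}x\notin C$ or $k^{-1}x$ is a density point of $C$. In the second case $x$ is a density point of $kC$, so $kC\not\subset\operatorname{Fix}g$.

Thus the event $x\in kC\subset\operatorname{Fix}g$ is null. Take the union over the countably many $x$. ∎

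**Automata of polynomial activity satisfy (b).** These automorphisms form a group, and in their minimal automata the cycles through nontrivial states are pairwise disjoint [S]. Along a point of $\partial\operatorname{Fix}g$, all sections of $g$ are nontrivial. The corresponding path in the automaton eventually follows one cycle, so there are only countably many such points. None is a density point, because the finitely many nontrivial sections each move a set of positive measure.

**The groups $G_\omega$ satisfy (b).** By length contraction [G], at some level all sections of a given element are trivial or are standard generators of the shifted group. The rooted generator has no fixed points. For a directed generator $s$ we have $\partial\operatorname{Fix}s\subset\{1^\infty\}$. If $1^\infty$ is a boundary point, then $s$ moves every point of $X_{1^n0}$ for infinitely many $n$. So $1^\infty$ is not a density point.

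Tameness cannot be dropped from Theorem C.

**Proposition 6.** There is a countable amenable branch group that is not Hilbert–Schmidt stable. In particular, it is not tame.

*Proof.* By Eckhardt [E], there is a finitely generated residually finite amenable group $\Gamma$ that is not Hilbert–Schmidt stable. By [HS], there are $\psi\in\mathrm{Tr}(\Gamma)$ and $0<\varepsilon<1$ such that no trace within uniform distance $\varepsilon$ of $\psi$ is a limit of normalized finite-dimensional traces.

Choose decreasing finite-index normal subgroups $\Gamma_j$, $j\ge1$, with trivial intersection. Form a finite $\Gamma$-set $A_j$ by adding fixed points to $\Gamma/\Gamma_j$ until $|\Gamma/\Gamma_j|\le2^{-j}\varepsilon|A_j|$. Let $T$ have levels $V_n=A_1\times\dots\times A_n$.

For each $n$, the group $\Gamma$ acts faithfully and coordinatewise on $\prod_{j>n}A_j$. Let $G_n$ consist of the automorphisms of $T$ whose sections at level $n$ all lie in this copy of $\Gamma$. Then $G_0=\Gamma$, $G_n\le G_{n+1}$, and $G_n$ contains $\Gamma^{V_n}$ with finite index.

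So $G=\bigcup_nG_n$ is countable, amenable and level-transitive. Its subgroup $R(n)$ is the whole stabilizer of level $n$, so $G$ is branch.

The function
$$\tau_n(g)=\frac1{|V_n|}\sum_{v\in V_n,\ gv=v}\psi(g|_v)$$
is a trace on $G_n$. Indeed, it is the composition of $\operatorname{tr}\otimes\psi$ with the unitary representation $g\mapsto\sum_vE_{gv,v}\otimes g|_v$, where the $E_{w,v}$ are matrix units. For $\gamma\in G_0$ we have $|\tau_n(\gamma)-\psi(\gamma)|\le\varepsilon$.

A subsequence of $(\tau_n)$ converges pointwise to a trace $\tau$ on $G$. The restriction of $\tau$ to $G_0$ is not a limit of normalized finite-dimensional traces, so neither is $\tau$. By [HS], $G$ is not Hilbert–Schmidt stable. ∎
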